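\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[top=4cm,bottom=4cm,right=3cm,left=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\rd}{\,{\rm d}}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\tr}{{\rm tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Isoperimetric inequalities in spheres]{Sharp isoperimetric inequalities for surfaces in spheres of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a compact surface $\Sigma$ immersed in the unit sphere $\Sp^N$, with area $A\le 4\pi/5$, boundary length $L$ and mean curvature vector $H$, satisfies
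\[
\Big(L+\int_\Sigma|H|\rd A\Big)^2\ge 4\pi A-A^2,
\]
with equality only for totally geodesic round disks. The topology of $\Sigma$ and the dimension $N$ are arbitrary. The same inequality holds, without a bound on the area, for surfaces lying in a ball of radius $\pi/4$. For all compact surfaces in $\Sp^N$ we prove $L+\int_\Sigma|H|\rd A\ge 2\sqrt{\pi A}\,(1-\frac{A}{4\pi})$, in which both constants are optimal.
\end{abstract}

\maketitle

\section{Introduction}

The classical isoperimetric inequality on the unit sphere $\Sp^2$ (see e.g.\ \cite{Oss78}) says that the area $A$ and the boundary length $L$ of a domain satisfy
\begin{equation}\label{classical}
L^2\ge 4\pi A-A^2,
\end{equation}
and that geodesic disks are the only extremal domains. By the Gauss equation and Bol's inequality \cite{Bol41}, \eqref{classical} remains true for simply connected minimal surfaces in $\Sp^N$. Whether it holds for minimal surfaces of arbitrary topology is a long-standing question, which goes back to the work of Choe--Gulliver \cite{CG92}; see also the survey \cite{Cho05}.

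The corresponding Euclidean problem, initiated by Carleman \cite{Car21}, was solved by Brendle \cite{Bre21} in codimension at most two. Very recently Li--Wu--Zhou removed the restriction on the codimension for surfaces.

\begin{thmx}[{\cite[Theorem 1.2]{LWZ26}}]\label{ThmA}
Let $\Sigma$ be a compact surface immersed in $\R^N$, with area $A$, boundary length $L$ and mean curvature vector $H$. Then
\[
L+\int_\Sigma|H|\rd A\ge 2\sqrt{\pi A},
\]
and equality characterizes round planar disks.
\end{thmx}

Less is known in the sphere. Choe--Gulliver \cite{CG92} obtained a sharp inequality for a modified area when the boundary is radially connected. For arbitrary boundaries there are the inequality of Hoffman--Spruck \cite{HS74} and Choe's inequality $L^2\ge 2\pi A-A^2$ \cite{Cho99}, which need a smallness assumption on the area or on the diameter and are not sharp. Applied to a minimal surface in $\Sp^N\subset\R^{N+1}$, Theorem \ref{ThmA} gives $L\ge2\sqrt{\pi A}-2A$. This has the right leading term, but it is strict on every geodesic disk and says nothing when $A\ge\pi$.

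In this paper we prove \eqref{classical} in every codimension and for every topology, for areas up to one fifth of the area of $\Sp^2$. Throughout, a \textit{surface in $\Sp^N$} is a smooth immersion of a nonempty compact two-dimensional manifold $\Sigma$ into $\Sp^N$, $N\ge2$. It may be disconnected or nonorientable, and its boundary may be empty. We write $A=|\Sigma|$ and $L=|\p\Sigma|$, and $H$ is the trace of the second fundamental form of $\Sigma$ in $\Sp^N$. Our main result is the following.

\begin{theorem}\label{Thm-main}
Let $\Sigma$ be a surface in $\Sp^N$ with $A\le 4\pi/5$. Then
\begin{equation}\label{ineq-main}
\Big(L+\int_\Sigma|H|\rd A\Big)^2\ge 4\pi A-A^2 .
\end{equation}
Equality holds if and only if $\Sigma$ is a geodesic disk in a great two-sphere.
\end{theorem}

The bound on the area can be replaced by a condition on the position of $\Sigma$.

\begin{corollary}\label{Cor-ball}
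Let $\Sigma$ be a surface in $\Sp^N$ which lies in a closed geodesic ball of radius $\pi/4$. Then \eqref{ineq-main} holds, and equality holds if and only if $\Sigma$ is a geodesic disk in a great two-sphere.
\end{corollary}

We do not settle the question completely: for general surfaces with $4\pi/5<A<4\pi$ we are not able to prove \eqref{ineq-main}. For these areas we obtain it up to the factor $1-A/4\pi$ on the right-hand side. This is the content of our second theorem, which has no smallness assumption.

\begin{theorem}\label{Thm-all}
Every surface in $\Sp^N$ satisfies
\begin{equation}\label{ineq-all}
L+\int_\Sigma|H|\rd A\ge 2\sqrt{\pi A}\,\Big(1-\frac{A}{4\pi}\Big).
\end{equation}
\end{theorem}

Small geodesic disks show that the constant $2\sqrt\pi$ in \eqref{ineq-all} cannot be increased, and great two-spheres show that the constant $1/4\pi$ cannot be decreased. Since $(1-s)^2\ge\frac12-s$, Theorem \ref{Thm-all} implies $L^2\ge2\pi A-A^2$ for all minimal surfaces in $\Sp^N$, whatever their diameter.

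Let us describe the proof. We look for a function on the sphere which has a sharp Lipschitz bound and a large Laplacian on $\Sigma$. The logarithmic potential $V$ of a density $w$ on $\Sigma$ has a large Laplacian, as in Simon's proof of $L^2\ge 2\pi A$ in $\R^N$ (see \cite[Section 4]{Top08}). In the plane the sharp bound on its gradient is the inequality of Ahlfors--Beurling \cite{AB50}, but in higher codimension the sheets of $\Sigma$ may accumulate and this bound fails. We therefore replace $V$ by a sup-convolution $\Phi$ (cf.\ \cite{LL86}), which is Lipschitz by construction. The cost function is chosen so that $\Phi$ is touched from below by Kelvin transforms of $V$, as in the method of moving spheres \cite{LZ95}. This already gives Theorem \ref{Thm-all}. With the cost function that is exact on geodesic disks, the positive curvature of $\Sp^N$ produces an error on tilted tangent planes. The main step, Proposition \ref{Prop-key}, bounds this error by a nonlocal measure of non-flatness. The density $w$ is then chosen so as to compensate for it. The Laplacian bound is integrated by touching $\Phi$ with the solution of a Neumann problem, as in \cite{Cab08,Bre21}. Theorem \ref{ThmA} is not used.

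\subsection*{Outline of the paper}
Section \ref{Sec-2} contains the facts we need on logarithmic potentials, inversions and sup-convolutions. Theorem \ref{Thm-main} is proved in Section \ref{Sec-3}. In Section \ref{Sec-4} we turn to surfaces of arbitrary area and prove Theorem \ref{Thm-all} and Corollary \ref{Cor-ball}.

\section{Preliminaries}\label{Sec-2}

\subsection*{Notations}
It will be important to have one spare dimension. We regard $\Sp^N\subset\R^{N+1}$ as an equator of
\[
S\coloneqq\Sp^{N+1}\subset\R^{N+2}.
\]
The distance, gradient and Hessian of $S$ are denoted by $d$, $\na$ and $\na^2$. For $x\in S$ and a two-plane $T\subset T_xS$, we write $\tr_T$ for the trace over $T$, and $y^\perp$ for the projection of $y\in\R^{N+2}$ onto the orthogonal complement of $T$ in $T_xS$. Points of $\Sigma$ are identified with their images when no confusion can arise. A function $f$ \textit{supports} $\Phi$ at $x$ if it is smooth near $x$ in $S$, $f\le\Phi$ near $x$, and $f(x)=\Phi(x)$. The letter $a$ denotes a number in $(0,1)$, and
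\[
\lambda\coloneqq1-a .
\]

\subsection{Logarithmic potentials}

For $y\in\R^{N+2}$ with $|y|\le1$ put $\ell_y(x)=1-\ip xy$.

\begin{lemma}\label{Lem-log}
If $\ell_y(x)>0$, then for every two-plane $T\subset T_xS$,
\begin{equation}\label{eq-log}
\tr_T\na^2\log\ell_y=-1+\frac{1-|y|^2+|y^\perp|^2}{\ell_y^2}.
\end{equation}
\end{lemma}

\begin{proof}
The gradient of $\ell_y$ is minus the tangential part of $y$, and its Hessian is $1-\ell_y$ times the metric. Hence the left-hand side equals $2(1-\ell_y)/\ell_y-|y^T|^2/\ell_y^2$, where $y^T$ is the projection of $y$ onto $T$. Now insert $|y^T|^2=|y|^2-(1-\ell_y)^2-|y^\perp|^2$.
\end{proof}

Let $\nu$ be a probability measure with compact support in the open unit ball of $\R^{N+1}$. Its \textit{potential of mass $a$} is the smooth function
\[
V(x)=a\int\log\ell_y(x)\rd\nu(y),\qquad x\in S .
\]
By Lemma \ref{Lem-log},
\begin{equation}\label{eq-V}
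\tr_T\na^2V=-a+P+E,\qquad P=a\int\frac{1-|y|^2}{\ell_y^2}\rd\nu,\quad E=a\int\frac{|y^\perp|^2}{\ell_y^2}\rd\nu .
\end{equation}
Here $P=P(x)$ and $E=E(x,T)$ are nonnegative.

The measures we use come from densities on $\Sigma$. Let $w\ge0$ be continuous on $\Sigma$ with $\int_\Sigma w\rd A=4\pi a$. For $q\in(0,1)$, let $\nu_q$ be the image of $w\rd A/(4\pi a)$ under $y\mapsto qy$. For $x\in\Sigma$ we denote the corresponding quantities in \eqref{eq-V}, taken with $T=T_x\Sigma$, by $P_q(x)$ and $E_q(x)$. They are continuous on $\Sigma$.

\begin{lemma}\label{Lem-density}
At every interior point $x$ of $\Sigma$ we have $\liminf_{q\to1}P_q(x)\ge w(x)$.
\end{lemma}

\begin{proof}
We have
\[
P_q(x)=\frac1{4\pi}\int_\Sigma\frac{1-q^2}{(1-q\ip xy)^2}\,w(y)\rd A(y).
\]
In normal coordinates $\xi$ of $\Sigma$ at $x$, $1-\ip xy=\frac12|\xi|^2+o(|\xi|^2)$. Substituting $\xi=\sqrt{2(1-q)}\,\xi'$ and using Fatou's lemma, we find that the lower limit is at least $\frac{w(x)}\pi\int_{\R^2}(1+|\xi'|^2)^{-2}\rd\xi'=w(x)$.
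\end{proof}

\subsection{Inversions}

Fix $r\in(0,\pi/2)$ and $o\in S$. The inversion in the boundary of the ball $B_r(o)$ is
\[
I(x)=k(x)\big(x-\mu(x)o\big),\qquad \mu(x)=\frac{2(\ip xo-\cos r)}{\sin^2r},\quad k(x)=\frac1{1-\mu(x)\cos r}.
\]
It is a smooth map of $S$ to itself, and $k\ge1$ on $B_r(o)$. A point $x\in B_r(o)$ at distance $\rho$ from $o$ is sent to the point on the same geodesic ray from $o$ at distance $\rho'\in(r,\pi]$, with $I(o)=-o$. If $t=\tan\frac\rho2$ and $t_0=\tan\frac r2$, then
\begin{equation}\label{eq-inv}
t\tan\frac{\rho'}2=t_0^2,\qquad k=\frac{\sin\rho'}{\sin\rho}=\frac{t_0^2(1+t^2)}{t^2+t_0^4},\qquad\frac{{\rm d}\rho'}{{\rm d}\rho}=-k .
\end{equation}
Directly from the definition of $I$,
\begin{equation}\label{eq-star}
\ell_y(I(x))=k(x)\,\ell_y^*(x),\qquad \ell^*_y(x)\coloneqq\ell_y(x)+\mu(x)\big(\ip yo-\cos r\big).
\end{equation}
If $|y|<1$, then $\ell_y^*$ is an affine function which is positive on $S$. So it is a positive multiple of $\ell_{y^*}$ for some $|y^*|<1$, and Lemma \ref{Lem-log} applies to it. We obtain the following.

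\begin{lemma}\label{Lem-Kelvin}
The Kelvin transform $V^*\coloneqq V\circ I-a\log k=a\int\log\ell_y^*\rd\nu$ satisfies
\[
\tr_T\na^2V^*\ge-a+a\int\big(\p_n\log\ell^*_y\big)^2\rd\nu
\]
for every two-plane $T\subset T_xS$ and every unit vector $n\in T_xS$ orthogonal to $T$.
\end{lemma}

\subsection{Sup-convolutions}

Let $\psi=\psi(\rho)$ be a smooth function of $\cos\rho$ on $[0,r]$, with $\psi(r)=0$ and $\psi'\ge0$. As $\rho$ decreases from $r$ to $0$, the distance $D=\rho'-\rho$ between $x$ and $I(x)$ increases from $0$ to $\pi$. We can therefore define a continuous function $c$ on $[0,\pi]$, with $c(0)=0$, by
\begin{equation}\label{def-c}
c(D)=a\log k-\psi(\rho).
\end{equation}
By \eqref{eq-inv} we have ${\rm d}D/{\rm d}\rho=-(1+k)$ and ${\rm d}\log k/{\rm d}\rho=-(\cos\rho+\cos\rho')/\sin\rho$. Hence, for $0<D<\pi$,
\begin{equation}\label{eq-cprime}
c'(D)=a\cot\frac{\rho+\rho'}2+\frac{\psi'(\rho)}{1+k}=\frac{a(1-t_0^2)\,t}{t^2+t_0^2}+\frac{\psi'(\rho)}{1+k}\ \ge0 .
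\end{equation}
We set
\begin{equation}\label{def-Phi}
\Phi(x)=\max_{x'\in S}\big\{V(x')-c(d(x,x'))\big\},\qquad x\in S.
\end{equation}

\begin{proposition}\label{Prop-sup}
Assume that $c'\le G$. Then $\Phi$ is $G$-Lipschitz. Let $x\in S$, let $x'$ be a maximum point in \eqref{def-Phi}, and put $D=d(x,x')$.
\begin{enumerate}
\item If $D=0$, then $V$ supports $\Phi$ at $x$.
\item If $D>0$, then there is $o\in S$ with $x\in B_r(o)$ and $I(x)=x'$. With $\rho=d(o,\cdot)$, the function
\[
f=V^*+\psi(\rho)
\]
supports $\Phi$ at $x$. If moreover $x\ne o$, then $\na f(x)=c'(D)\na\rho(x)$.
\end{enumerate}
\end{proposition}

\begin{proof}
$\Phi$ is a maximum of $G$-Lipschitz functions, and (1) follows from $\Phi\ge V$.

For (2), take $\rho_0\in[0,r)$ with $\rho_0'-\rho_0=D$. Prolong a minimizing geodesic from $x'$ to $x$ beyond $x$ by the length $\rho_0$, and let $o$ be its endpoint. Then $I(x)=x'$. Put $F(\xi,\xi')=V(\xi')-c(d(\xi,\xi'))$. By \eqref{def-c}, $f(\xi)=F(\xi,I(\xi))\le\Phi(\xi)$ for all $\xi\in B_r(o)$, with equality at $x$.

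If $x\neq o$, then $0<D<\pi$ and $F$ is smooth near $(x,x')$. Its derivative in $\xi'$ vanishes there, because $x'$ is a maximum point. So $\na f(x)$ is the gradient of $-c(d(\cdot,x'))$ at $x$, which is $c'(D)\na\rho(x)$.
\end{proof}

The next lemma turns pointwise information on supporting functions into an isoperimetric inequality.

\begin{lemma}\label{Lem-integrate}
Let $\Phi$ be $G$-Lipschitz on $S$, and let $h$ be continuous on a surface $\Sigma$. Suppose that at each $x\in\Sigma$ some function $f$ supporting $\Phi$ satisfies $\tr_{T_x\Sigma}\na^2f\ge h(x)$. Then
\[
\int_\Sigma h\rd A\le G\Big(L+\int_\Sigma|H|\rd A\Big).
\]
\end{lemma}

\begin{proof}
We may assume that $\Sigma$ is connected. If the assertion fails, there are $G'>G$ and a smooth function $h_1<h-G|H|$ with $\int_\Sigma h_1\rd A=G'L$. Let $u$ solve $\Delta_\Sigma u=h_1$, with outward conormal derivative $G'$ on $\p\Sigma$. Let $x$ be a maximum point of $\Phi-u$ on $\Sigma$. Since $G'>G$, it is an interior point. The function $f$ which supports $\Phi$ at $x$ has $|\na f(x)|\le G$, and $f-u$ has a local maximum on $\Sigma$ at $x$. Thus
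\[
h_1(x)\ge\Delta_\Sigma f(x)=\tr_{T_x\Sigma}\na^2f+\ip H{\na f}\ge h(x)-G|H(x)|,
\]
a contradiction.
\end{proof}

\section{The sharp isoperimetric inequality}\label{Sec-3}

In this section $0<a\le1/5$. We choose $r$ so that a geodesic disk of radius $r$ in $\Sp^2$ has area $4\pi a$, and we let $\psi$ be the radial solution of $\Delta\psi=1$ on that disk:
\begin{equation}\label{choice}
\sin^2\frac r2=a,\qquad \psi(\rho)=\log\frac{1+\cos r}{1+\cos\rho},\qquad G=\sqrt{a\lambda}.
\end{equation}
Then $t_0^2=a/\lambda$ and $\psi'=t$. By \eqref{eq-inv}, $1+k=(t^2+t_0^2)/(\lambda(t^2+t_0^4))$, so \eqref{eq-cprime} becomes
\begin{equation}\label{eq-g}
c'(D)=\lambda t\le\lambda t_0=G .
\end{equation}
It is convenient to use the parameter
\[
\delta=1-\frac{t^2}{t_0^2}\in[0,1],\qquad\text{and to put}\quad\kappa=\lambda(1+t^2)=1-a\delta .
\]
From $1+\cos\rho=2\lambda/\kappa$, $1+\cos r=2\lambda$ and \eqref{eq-inv} we get
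\begin{equation}\label{eq-delta1}
\psi=\log\kappa,\qquad k=\frac\kappa{1-\lambda\delta},\qquad\cos\rho-\cos r=\frac{2a\lambda\delta}\kappa,\qquad\sin\rho=\frac{2\lambda t}\kappa .
\end{equation}
Consequently, by \eqref{def-c} and by \eqref{eq-star} with $y=x$,
\begin{equation}\label{eq-delta2}
c(D)=-a\log(1-\lambda\delta)-\lambda\log(1-a\delta),\qquad 1-\cos D=\frac{2a\lambda\delta^2}{(1-a\delta)(1-\lambda\delta)} .
\end{equation}

We begin with an elementary estimate. All decimal numbers in it are exact. Put
\[
\chi(z)=\log\frac{26}{1+25z},\qquad z\ge0 .
\]

\begin{lemma}\label{Lem-elementary}
Let $0<\delta\le1$. Let $z\ge0$ and $\alpha$ be bounded measurable functions on a probability space with measure $\nu$, and put $\beta=z\alpha+1-z$. If
\[
\int\beta\rd\nu=0\qquad\text{and}\qquad\int\chi(z)\rd\nu\ge0.512\,\delta+0.059\,\delta^2,
\]
then
\[
Q\coloneqq\int\big(\alpha^2+0.64\,\beta^2\big)\rd\nu\ge0.16\,\delta^2 .
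\]
\end{lemma}

\begin{proof}
Write $p=1-z\le1$ and $\gamma=25/26$, so that $\chi=-\log(1-\gamma p)$. Put $W=1+0.64z^2=1.64-1.28p+0.64p^2$. We first show that
\begin{equation}\label{eq-chi}
W\chi\le1.64\,\gamma p+1.69\,p^2 .
\end{equation}

Let $0\le p\le1$. The power series of $\chi$ in $p$ has positive coefficients with sum $\log26$. As $\gamma^2/2<0.463$ and $\log26-\gamma-\gamma^2/2<1.835$, we have
\[
\chi\le\gamma p+0.463p^2+1.835p^3\le\gamma p+0.5p^2+1.8p^3 .
\]
Therefore
\[
W\chi\le1.64\,\gamma p+p^2\big[(0.82-1.28\gamma)+(2.312+0.64\gamma)p-1.984p^2+1.152p^3\big].
\]
The derivative of the bracket is a quadratic polynomial without real roots. So the bracket is increasing, and its value at $p=1$ is $2.3-0.64\gamma<1.69$.

For $-1\le p\le0$ we use $\chi\le\gamma p+0.5p^2$, which gives
\[
W\chi\le1.64\,\gamma p+p^2\big[(0.82-1.28\gamma)-0.64(1-\gamma)p+0.32p^2\big].
\]
Here the bracket is negative. For $p\le-1$ the left-hand side of \eqref{eq-chi} is negative and the right-hand side is positive. This proves \eqref{eq-chi}.

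Next let $m\ge0$. Minimizing over $\alpha$ and using $1.64z^2=W-2p+p^2$, we find
\begin{align*}
\alpha^2+0.64\beta^2+3.28\,m\beta&\ge\frac{0.64p^2+3.28\,mp-(1.64\,m)^2z^2}W\\
&=\frac{(0.64-1.64m^2)p^2+3.28\,m(1+m)p}W-1.64m^2 .
\end{align*}
Put $\Lambda=2.08\,m(1+m)$, so that $1.64\gamma\Lambda=3.28\,m(1+m)$. If $m\le0.147$, then $1.69\Lambda\le0.6\le0.64-1.64m^2$. By \eqref{eq-chi}, the last line above is then at least $\Lambda\chi-1.64m^2$. Since $\beta$ has mean zero, integration yields
\[
Q\ge\Lambda\big(0.512\,\delta+0.059\,\delta^2\big)-1.64m^2\qquad\text{for }0\le m\le0.147 .
\]
If $\delta\le0.49$, take $m=0.3\delta$. Then $Q\ge(0.624\cdot0.512-0.1476)\delta^2\ge0.17\delta^2$. If $\delta\ge0.49$, take $m=0.147$. Then $\Lambda\ge0.35$ and
\[
Q-0.16\delta^2\ge-0.14\delta^2+0.1792\delta-0.0355 .
\]
The right-hand side is concave in $\delta$, and it is positive at $\delta=0.49$ and at $\delta=1$.
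\end{proof}

The following proposition is the core of the proof, and the only place where we need $a\le1/5$ rather than $a\le 1/2$.

\begin{proposition}\label{Prop-key}
Let $0<a\le1/5$, let $V$ be a potential of mass $a$, and define $\Phi$ by \eqref{def-Phi} with the choices \eqref{choice}. For every $x\in\Sp^N$ and every two-plane $T\subset T_x\Sp^N$ there is a function $f$ supporting $\Phi$ at $x$ such that
\begin{equation}\label{eq-key}
\tr_T\na^2f\ge\min\big\{P+E-a,\ \lambda-\min(E,a)\big\},
\end{equation}
where $P=P(x)$ and $E=E(x,T)$ are given by \eqref{eq-V}.
\end{proposition}

\begin{proof}
Let $x'$ be a maximum point in \eqref{def-Phi}. If $x'=x$, we take $f=V$ and use \eqref{eq-V}. Otherwise let $o$ and $f=V^*+\psi(\rho)$ be given by Proposition \ref{Prop-sup}(2). From now on $\rho$, $t$, $\delta$, $\kappa$, $k$ and $D$ are evaluated at $x$. Up to a constant, $\psi(\rho)$ equals $-\log\ell_{-o}$, so Lemma \ref{Lem-log} gives
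\[
\tr_T\na^2\psi(\rho)=1-\frac{|o^\perp|^2}{(1+\cos\rho)^2}.
\]
If $o^\perp=0$, then $\tr_T\na^2f\ge\lambda$ by Lemma \ref{Lem-Kelvin}, and we are done. So assume $o^\perp\ne0$. Then $0<\delta<1$, and $(\na\rho)^\perp=sn$ with $0<s\le1$ and a unit vector $n$. In particular $\ip on=-s\sin\rho$.

Consider the following functions of $y$, in which $\ell_y$ and $\ell_y^*$ are evaluated at $x$:
\[
\alpha^*=-\p_n\log\ell_y^*,\qquad z=\frac{\ell_y}{\kappa\,\ell_y^*}=\frac{\ell_y(x)}{(1-\lambda\delta)\,\ell_y(x')} .
\]
The second expression for $z$ comes from \eqref{eq-star} and \eqref{eq-delta1}. By Proposition \ref{Prop-sup}(2) and \eqref{eq-g}, $\na V^*(x)=(\lambda t-t)\na\rho=-at\na\rho$. Hence $\int\alpha^*\rd\nu=ts$, and Lemma \ref{Lem-Kelvin} yields
\begin{equation}\label{eq-trace}
\tr_T\na^2f\ge-a+a\int(\alpha^*)^2\rd\nu+1-t^2s^2=\lambda-\lambda t^2s^2+a\int(\alpha^*-ts)^2\rd\nu .
\end{equation}
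Since $\lambda t^2\le a$, the right-hand side is at least $\lambda-a$. It remains to show that it is also at least $\lambda-E$, that is,
\begin{equation}\label{eq-goal}
E+a\int(\alpha^*-ts)^2\rd\nu\ge\lambda t^2s^2 .
\end{equation}
We first extract some information from the maximality of $x'$.

\medskip
{\bf Claim.} $\int\chi(z)\rd\nu\ge0.512\,\delta+0.059\,\delta^2$.
\medskip

Put $\delta_1=\delta/5$ and $\kappa_1=1-a\delta_1$, and let $D_1<D$ be the distance which corresponds to $\delta_1$. By \eqref{eq-delta2} and the identity $(1-a\delta)(1-\lambda\delta)=1-\delta+a\lambda\delta^2$,
\[
\tau\coloneqq\frac{1-\cos D_1}{1-\cos D}=\frac{\kappa(1-\lambda\delta)}{25\kappa_1(1-\lambda\delta_1)},\qquad1-\tau=\frac{24-4\delta}{25\kappa_1(1-\lambda\delta_1)} .
\]
Now we use the spare dimension. There is a point $x_1\in S$ which has the same projection onto $\R^{N+1}$ as $(1-\tau)x+\tau x'$. Since $x$ and the support of $\nu$ lie in $\R^{N+1}$, we have $d(x,x_1)=D_1$ and
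\[
\frac{\ell_y(x_1)}{\ell_y(x')}=\tau+(1-\tau)(1-\lambda\delta)z=\frac{1-\lambda\delta}{1-\lambda\delta_1}\cdot\frac{\kappa+(24-4\delta)z}{25\kappa_1}.
\]
The maximality of $x'$ gives $V(x_1)-V(x')\le c(D_1)-c(D)$. In view of \eqref{eq-delta2}, this reads
\[
\int\log\frac{\kappa+(24-4\delta)z}{25}\rd\nu\le\log\kappa_1-\lambda\int_{\delta/5}^\delta\frac{{\rm d}\xi}{1-a\xi}\le-\frac{a\delta}5-\frac{4\lambda\delta}5-\frac{12a\lambda\delta^2}{25}.
\]
The last expression is increasing in $a$. So it is at most $-0.68\,\delta-0.0768\,\delta^2$, its value at $a=1/5$.

Put $Z=\kappa+24-4\delta$ and $\theta=26(24-4\delta)/(25Z)$. Since $25\kappa\ge25-5\delta\ge24-4\delta$, we have $0<\theta\le1$. By the concavity of the logarithm,
\[
\log\frac{\kappa+(24-4\delta)z}Z=\log\Big(\theta\,\frac{1+25z}{26}+1-\theta\Big)\ge-\theta\chi(z).
\]
Moreover, $\log(Z/25)\ge\log(1-0.168\delta)\ge-0.168\,\delta-0.017\,\delta^2$. Altogether,
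\[
\theta\int\chi(z)\rd\nu\ge0.512\,\delta+0.059\,\delta^2,
\]
and the claim follows.

We can now prove \eqref{eq-goal}. By \eqref{eq-delta1},
\[
\sigma\coloneqq\frac{s\sin\rho}{\cos\rho-\cos r}=\frac{ts}{a\delta}>0 .
\]
Differentiating \eqref{eq-star} in the direction $n$, we get $-\p_n\ell_y^*=\ip yn+\sigma(\ell_y^*-\ell_y)$. Put $\alpha=\ip yn/(\sigma\ell_y)$ and $\beta=z\alpha+1-z$. Then
\[
\alpha^*-ts=\sigma\kappa z\alpha+\sigma(1-\kappa z)-a\delta\sigma=\sigma\kappa\beta .
\]
In particular $\int\beta\rd\nu=0$, and by the claim Lemma \ref{Lem-elementary} applies. We have $E\ge a\sigma^2\int\alpha^2\rd\nu$, $\kappa^2\ge0.64$ and $a\lambda\le0.16$. Therefore
\[
E+a\int(\alpha^*-ts)^2\rd\nu\ge a\sigma^2\int(\alpha^2+0.64\beta^2)\rd\nu\ge a\sigma^2\cdot a\lambda\delta^2=\lambda t^2s^2 .
\]
This is \eqref{eq-goal}.
\end{proof}

It remains to choose the density $w$. The idea is to put less mass where $\Sigma$ is not flat. For an embedded surface $\Sigma\subset\Sp^N$ and $w\in C(\Sigma)$ we define
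\[
e_w(x)=\int_\Sigma K(x,y)w(y)\rd A(y),\qquad K(x,y)=\frac{|y^\perp|^2}{4\pi(1-\ip xy)^2},
\]
where $\perp$ refers to $T_x\Sigma$.

\begin{lemma}\label{Lem-weight}
If $\Sigma$ is embedded, there is a continuous function $w:\Sigma\to[0,1]$, not identically zero, such that
\begin{equation}\label{eq-w}
w=\max\{1-2e_w,\,0\}.
\end{equation}
Moreover, $E_q\to e_w$ pointwise on $\Sigma$ as $q\to1$.
\end{lemma}

\begin{proof}
Since $\Sigma$ is compact and embedded, $|y^\perp|\le C|x-y|^2=2C(1-\ip xy)$. Thus $K$ is bounded, and it is continuous off the diagonal. It follows that $x\mapsto K(x,\cdot)$ is continuous with values in $L^1(\Sigma)$, so $w\mapsto e_w$ is a compact operator on $C(\Sigma)$. Schauder's theorem on the set $\{0\le w\le1\}$ gives a solution of \eqref{eq-w}, and $w=0$ is not a solution. The last assertion follows by dominated convergence, because $1-q\ip xy\ge q(1-\ip xy)$.
\end{proof}

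\begin{proof}[Proof of Theorem \ref{Thm-main}]
Write $M=\int_\Sigma|H|\rd A$. Assume first that $\Sigma$ is embedded. Let $w$ be given by Lemma \ref{Lem-weight}, and put $e=e_w$ and $a=\frac1{4\pi}\int_\Sigma w\rd A$. Then $0<a\le A/4\pi\le1/5$. We apply Proposition \ref{Prop-key} to the potential of $\nu_q$, and then Lemma \ref{Lem-integrate}. This gives
\[
G(L+M)\ge\int_\Sigma\min\big\{P_q+E_q-a,\ \lambda-\min(E_q,a)\big\}\rd A .
\]
The integrand is at least $-a$. Letting $q\to1$ and using Fatou's lemma with Lemmas \ref{Lem-density} and \ref{Lem-weight}, we obtain
\[
G(L+M)\ge\int_\Sigma\min\big\{w+e-a,\ \lambda-\min(e,a)\big\}\rd A .
\]
The new integrand is at least $\frac12(1-2a+w)$. Indeed, where $e\le\frac12$ we have $w=1-2e$, so that $w+e-a=\lambda-e=\frac12(1-2a+w)$. Where $e>\frac12$ we have $w=0$, and both entries of the minimum are at least $\frac12-a$. Hence
\[
2G(L+M)\ge(1-2a)A+4\pi a=\lambda A+a(4\pi-A).
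\]
Since $G=\sqrt{a\lambda}$ and $2G\le1$, we conclude that
\begin{equation}\label{eq-deficit}
L+M\ge\sqrt{A(4\pi-A)}+\Big(\sqrt{\lambda A}-\sqrt{a(4\pi-A)}\Big)^2 .
\end{equation}
This proves \eqref{ineq-main} for embedded surfaces.

For a general immersion $X$ we approximate in a higher-dimensional sphere, as is done in $\R^N$ in \cite{XZ26}. If $\Psi:\Sigma\to\R^l$ is an embedding, then
\[
X_\varepsilon=\frac{(X,\varepsilon\Psi)}{\sqrt{1+\varepsilon^2|\Psi|^2}}:\Sigma\to\Sp^{N+l}
\]
is an embedding for small $\varepsilon>0$, and it converges smoothly to $X$ as $\varepsilon\to0$. Remove from $\Sigma$ a small disk of radius $1/j$ about a fixed interior point, and then take $\varepsilon=\varepsilon_j$ small. We get embedded surfaces $\Sigma_j$ with $A_j\le4\pi/5$ and $(A_j,L_j,M_j)\to(A,L,M)$. So \eqref{ineq-main} holds for $\Sigma$.

We turn to the equality case. Geodesic disks in great two-spheres give equality. Conversely, assume that equality holds for $\Sigma$, and let $w_j$, $e_j$, $a_j$ belong to $\Sigma_j$. Then the last term in \eqref{eq-deficit} tends to zero along $\Sigma_j$. Therefore
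\[
\int_{\Sigma_j}\min(2e_j,1)\rd A=\int_{\Sigma_j}(1-w_j)\rd A=(1-a_j)A_j-a_j(4\pi-A_j)\longrightarrow0 .
\]
Along a subsequence, $e_j\to0$ and $w_j\to1$ almost everywhere on $\Sigma$. Fix a point $x$ with $e_j(x)\to0$. The kernels of $\Sigma_j$ at $(x,y)$ converge to $K(x,y)$ whenever $X(y)\ne X(x)$. So by Fatou's lemma $X(y)^\perp=0$ for almost every $y$, and hence for every $y$. This means that $\Sigma$ lies in the great two-sphere tangent to it at $x$. In particular $H=0$.

The multiplicity of $X$ is now an integer-valued function on $\Sp^2$ with integral $A$ and total variation at most $L$. Let $A^{(i)}$ be the area of the set where it is at least $i$. By the coarea formula and \eqref{classical},
\[
\sqrt{A(4\pi-A)}=L\ge\sum_{i\ge1}\sqrt{A^{(i)}(4\pi-A^{(i)})},\qquad\sum_{i\ge1}A^{(i)}=A .
\]
Strict concavity forces $A^{(1)}=A$. By the equality case of \eqref{classical}, the multiplicity is almost everywhere the indicator function of a geodesic disk. It is locally constant off $X(\p\Sigma)$, so $X(\p\Sigma)$ contains the boundary circle of this disk. That circle has length $L$, so $X$ maps $\p\Sigma$ onto it exactly once. Thus $\Sigma$ is the disk.
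\end{proof}

\section{Surfaces of arbitrary area}\label{Sec-4}

\subsection{An inequality with two optimal constants}

The error term $\lambda t^2s^2$ in \eqref{eq-trace} appears because the Hessian of the function $\psi$ in \eqref{choice} is not a multiple of the metric. If we take for $\psi$ an affine function of $\cos\rho$, there is no such term, and the price is a larger Lipschitz constant.

\begin{proof}[Proof of Theorem \ref{Thm-all}]
We may assume that $A<4\pi$. Take $w=1$, so that $a=A/4\pi\in(0,1)$, and choose
\[
\tan r=2\sqrt a,\qquad\psi(\rho)=\frac{\cos r-\cos\rho}{2\cos r}.
\]
In \eqref{eq-cprime} we have $k\ge1$, $\psi'\le\frac12\tan r$ and $t/(t^2+t_0^2)\le1/(2t_0)$. Therefore
\[
c'\le a\cot r+\tfrac14\tan r=\sqrt a .
\]
Let $V$ be the potential of $\nu_q$, and let $\Phi$ be defined by \eqref{def-Phi}. Fix $x\in\Sigma$ and put $T=T_x\Sigma$. In case (1) of Proposition \ref{Prop-sup}, the supporting function satisfies $\tr_T\na^2V\ge P_q-a$. In case (2), Lemma \ref{Lem-Kelvin} gives
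\[
\tr_T\na^2f\ge-a+\frac{\cos\rho}{\cos r}\ge1-a .
\]
By Lemma \ref{Lem-integrate},
\[
\sqrt a\,\Big(L+\int_\Sigma|H|\rd A\Big)\ge\int_\Sigma\big(\min(P_q,1)-a\big)\rd A .
\]
As $q\to1$, the right-hand side tends to $(1-a)A$ by Lemma \ref{Lem-density}. Since $A/\sqrt a=2\sqrt{\pi A}$, this is \eqref{ineq-all}.
\end{proof}

\subsection{Surfaces in a ball}

\begin{proof}[Proof of Corollary \ref{Cor-ball}]
By Theorem \ref{Thm-main} it suffices to show that \eqref{ineq-main} is strict when $A>4\pi/5$. Let $o$ be the center of the ball and put $v(x)=\ip xo$. On $\Sigma$ we have $v\ge1/\sqrt2$, $|\na v|\le1/\sqrt2$ and $\Delta_\Sigma v=-2v+\ip H{\na v}$. Integrating this identity over $\Sigma$, we get
\[
L+\int_\Sigma|H|\rd A\ge2A .
\]
Finally, $4A^2>4\pi A-A^2$ when $A>4\pi/5$.
\end{proof}

\begin{thebibliography}{LWZ26}

\bibitem[AB50]{AB50} L.~Ahlfors and A.~Beurling, \textit{Conformal invariants and function-theoretic null-sets}, Acta Math. \textbf{83} (1950), 101--129.

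\bibitem[Bol41]{Bol41} G.~Bol, \textit{Isoperimetrische Ungleichungen f\"ur Bereiche auf Fl\"achen}, Jber. Deutsch. Math.-Verein. \textbf{51} (1941), 219--257.

\bibitem[Bre21]{Bre21} S.~Brendle, \textit{The isoperimetric inequality for a minimal submanifold in Euclidean space}, J. Amer. Math. Soc. \textbf{34} (2021), 595--603.

\bibitem[Cab08]{Cab08} X.~Cabr\'e, \textit{Elliptic PDE's in probability and geometry: symmetry and regularity of solutions}, Discrete Contin. Dyn. Syst. \textbf{20} (2008), 425--457.

\bibitem[Car21]{Car21} T.~Carleman, \textit{Zur Theorie der Minimalfl\"achen}, Math. Z. \textbf{9} (1921), 154--160.

\bibitem[Cho99]{Cho99} J.~Choe, \textit{The isoperimetric inequality for minimal surfaces in a Riemannian manifold}, J. Reine Angew. Math. \textbf{506} (1999), 205--214.

\bibitem[Cho05]{Cho05} J.~Choe, \textit{Isoperimetric inequalities of minimal submanifolds}, in: Global theory of minimal surfaces, Clay Math. Proc. 2, Amer. Math. Soc., 2005, 325--369.

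\bibitem[CG92]{CG92} J.~Choe and R.~Gulliver, \textit{Isoperimetric inequalities on minimal submanifolds of space forms}, Manuscripta Math. \textbf{77} (1992), 169--189.

\bibitem[HS74]{HS74} D.~Hoffman and J.~Spruck, \textit{Sobolev and isoperimetric inequalities for Riemannian submanifolds}, Comm. Pure Appl. Math. \textbf{27} (1974), 715--727.

\bibitem[LL86]{LL86} J.-M.~Lasry and P.-L.~Lions, \textit{A remark on regularization in Hilbert spaces}, Israel J. Math. \textbf{55} (1986), 257--266.

\bibitem[LWZ26]{LWZ26} Y.~Li, Y.~Wu and J.~Zhou, \textit{The sharp isoperimetric inequality for minimal surfaces in arbitrary codimension}, arXiv:2612.22244 (2026).

\bibitem[LZ95]{LZ95} Y.~Y.~Li and M.~Zhu, \textit{Uniqueness theorems through the method of moving spheres}, Duke Math. J. \textbf{80} (1995), 383--417.

\bibitem[Oss78]{Oss78} R.~Osserman, \textit{The isoperimetric inequality}, Bull. Amer. Math. Soc. \textbf{84} (1978), 1182--1238.

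\bibitem[Top08]{Top08} P.~Topping, \textit{Relating diameter and mean curvature for submanifolds of Euclidean space}, Comment. Math. Helv. \textbf{83} (2008), 539--546.

\bibitem[XZ26]{XZ26} Z.-F.~Xu and Z.-N.~Zhu, \textit{Sharp Sobolev inequalities on minimal immersions via optimal transport}, arXiv:2610.13052 (2026).

\end{thebibliography}

\end{document}
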